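\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
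\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}

\begin{document}

\title[Anticyclotomic Twists over Quartic CM Fields]{Non-Vanishing of Anticyclotomic Twists of Hecke $L$-Functions over Quartic CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a quartic CM field which is not biquadratic, let $\varphi$ be a self-dual Hecke character of $K$, and let $P$ be a finite set of primes. We prove that $L(1/2,\varphi\chi)\neq0$ for all but finitely many anticyclotomic characters $\chi$ unramified outside $P$ for which the root number is $+1$. When $\varphi$ has weight two, all but finitely many of the twists with root number $-1$ have a simple central zero. This extends to such fields a theorem of Rohrlich for imaginary quadratic fields. For CM fields of higher degree, a finite exceptional set was previously known in $\Z_p$-towers ramified at a prime of degree one. In our setting the conductor can be as large as the fourth power of the size of a Galois orbit, and the off-diagonal terms of the first moment, taken in absolute value, can be as large as the main term. We show that they cancel by means of the equidistribution of a $p$-adic curve in a space of lattices. As a corollary, we determine up to $O(1)$ the analytic ranks of the associated abelian varieties in the anticyclotomic $\Z_p^2$-extension.
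\end{abstract}
\maketitle

\section{Introduction}
\subsection{Central Values in Anticyclotomic Towers}
Let $K$ be a CM field with maximal totally real subfield $F$, and let $\eta$ be the quadratic character of $K/F$. A unitary Hecke character $\varphi$ of $K$ is \textbf{self-dual} if its restriction to the ideles of $F$ is $\eta$. Its $L$-function then has a functional equation relating $L(s,\varphi)$ to $L(1-s,\varphi)$, with root number $W(\varphi)=\pm1$. A Hecke character $\chi$ of finite order is \textbf{anticyclotomic} if it is trivial on the ideles of $F$, in which case $\varphi\chi$ is again self-dual. For a finite set $P$ of rational primes, we write $\mathcal{X}_P$ for the group of anticyclotomic characters unramified outside $P$.

The central values $L(1/2,\varphi\chi)$ govern the ranks of CM abelian varieties in towers of ring class fields, and one expects that they rarely vanish unless the root number forces them to. For imaginary quadratic fields this is a theorem of Rohrlich \cite{Ro}, following work of Greenberg \cite{Gr}. If $\varphi$ is attached to a CM elliptic curve over $\Q$, then for all but finitely many $\chi\in\mathcal{X}_P$ the order of vanishing is $0$ or $1$, according to the root number. Jia \cite{Ji} has extended this to arbitrary class number.

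When $F\ne\Q$, the anticyclotomic extension of $K$ unramified outside $p$ has Galois group $\Z_p^{[F:\Q]}$, and two kinds of results are available. The first kind, due to Hida \cite{Hi} and Hsieh \cite{Hs1,Hs2}, gives non-vanishing on a Zariski dense set of characters under various hypotheses (see the introduction of \cite{BHTY} for its current status). This leaves room for all the characters of some $\Z_p$-subextension to be exceptional. The second kind is due to Burungale, He, Tian and Ye \cite[Theorem 1.1]{BHTY}. They show that only finitely many twists of root number $+1$ vanish in the $\Z_p$-extension attached to a prime of $F$ of \emph{degree one} which is unramified in $K$. The same restriction on the degree appears in recent work of Hung \cite{Hu} on Hilbert modular forms.

The restriction has a simple source. In a $\Z_p$-tower, the Galois conjugates of a character make up a positive proportion of the characters of its conductor. In a $\Z_p^2$-tower, a character of order $q$ has about $q$ conjugates among $q^2$ characters, and its $L$-function typically has conductor of size $q^4$. Our goal is to prove the analogue of Rohrlich's theorem in this situation.

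\subsection{Main Results}
Suppose that $[K:\Q]=4$. For a suitable pair of complex embeddings $\alpha\mapsto\alpha_1,\alpha_2$, a self-dual character satisfies
\[
\varphi((\alpha))=\varphi_\infty(\alpha):=\Big(\frac{\alpha_1}{|\alpha_1|}\Big)^{k_1}\Big(\frac{\alpha_2}{|\alpha_2|}\Big)^{k_2}
\]
for $\alpha$ congruent to $1$ modulo the conductor, where $k_1,k_2$ are odd and positive. We say that $\varphi$ has \textbf{weight two} if $k_1=k_2=1$. The quartic CM fields which are not biquadratic are exactly the CM fields of simple abelian surfaces.

\begin{theorem}\label{main}
Let $K$ be a quartic CM field which is not biquadratic, let $\varphi$ be a self-dual Hecke character of $K$, and let $P$ be a finite set of primes. For all but finitely many $\chi\in\mathcal{X}_P$, the following hold.
\begin{enumerate}
\item[(i)] If $W(\varphi\chi)=+1$, then $L(1/2,\varphi\chi)\neq0$.
\item[(ii)] If $W(\varphi\chi)=-1$ and $\varphi$ has weight two, then $L'(1/2,\varphi\chi)\neq0$.
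\end{enumerate}
\end{theorem}

No condition is imposed on the splitting of the primes in $P$, on the conductor of $\varphi$, or on the class number. The exceptional set is not effectively bounded. Our method does not cover biquadratic fields, where Lemma \ref{expansion} fails, nor fields of degree at least six.

\begin{corollary}\label{ranks}
Let $K$ be as above, and let $J/K$ be an abelian variety with $L(J/K,s)=\prod_i L(s-\frac12,\varphi_i)$, where the $\varphi_i$ are self-dual of weight two. Let $p$ be an odd prime such that each prime of $F$ above $p$ splits in $K$, and let $K_\infty$ be the anticyclotomic $\Z_p^2$-extension of $K$. Then, uniformly over the finite extensions $M$ of $K$ inside $K_\infty$,
\[
\operatorname{ord}_{s=1}L(J/M,s)=\#\{i:W(\varphi_i)=-1\}\cdot[M:K]+O(1).
\]
\end{corollary}

This applies, for instance, to the Jacobian of $y^2=x^5+1$ over $\Q(\zeta_5)$ and any $p\equiv1\ (5)$. Self-duality holds here because the Jacobian has real multiplication over $F$ \cite[Theorem 20.15]{Shi}.

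To prove Theorem \ref{main} we follow Greenberg and Rohrlich in averaging over Galois conjugates, that is, over certain powers of $\chi$. The ideals which survive the average are those whose $p$-adic angle lies within $1/q$ of a line determined by $\chi$. There are about $q$ such ideals of norm about $q^2$, and each has weight about $1/q$. We split the average into three terms:
\begin{itemize}
\item[$i)$] a term $S_{\rm low}$ from the ideals of bounded norm. Several of these may lie on the line, and we show by convexity that their total contribution is positive;
\item[$ii)$] a term $S_{\rm crit}$ from the ideals of norm comparable to the square root of the conductor. We write it as the integral of an automorphic function of mean zero along a curve which equidistributes;
\item[$iii)$] a term $S_{\rm rest}$ from the other ideals, for which we need a power saving over the bound given by the repulsion of angles.
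\end{itemize}

Several of the tools have a history. Lemma \ref{repulsion} is a $p$-adic form of the repulsion of Gaussian angles \cite[Lemma 2.1]{RW}, which Waxman \cite{Wa} combines with an average over the powers of a Hecke character. Ratner's theorem was brought into anticyclotomic towers by Vatsal \cite{Va} and Cornut \cite{Co}, and it is also used in \cite{BHTY}, where it is applied to a bounded number of translates of a full orbit of CM points. Masri and Yang \cite{MY} used equidistribution to average Hecke $L$-values over CM fields. Proposition \ref{equid} is modelled on Shah's work on expanding curves \cite{Sh}. Counting rational points near a curve by the non-divergence estimate of Kleinbock and Margulis \cite{KM} follows an idea found in \cite{BDV,BY}.

In Section 2 we describe the characters and their conjugates, and in Section 3 we set up the first moment. Section 4 contains the results on lattices, which are used in Section 5 to compute the three terms. Theorem \ref{main} and Corollary \ref{ranks} are proved in Section 6.

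\section{Hecke Characters}
We fix $K$, $\varphi$ and $P\neq\emptyset$ as in Theorem \ref{main}, and put $\ell=|P|$. Implied constants depend only on these data. A bar denotes complex conjugation, $x\mapsto x'$ is the non-trivial automorphism of $F$, and $N$ is the absolute norm. A \emph{$P$-number} is a positive integer all of whose prime factors lie in $P$.

Let $\psi=\varphi\chi$ with $\chi\in\mathcal{X}_P$. Since $\psi(\bar{\mathfrak a})=\overline{\psi(\mathfrak a)}$, the conductor $\ff$ of $\psi$ is stable under conjugation. It is divisible by every prime ramified in $K/F$, because $\eta$ is ramified there. With $A=(2\pi)^{-2}(|d_K|N\ff)^{1/2}$ and $\Gamma_k(s)=\Gamma(s+k_1/2)\Gamma(s+k_2/2)$, the function
\[
\Lambda(s,\psi)=A^s\Gamma_k(s)L(s,\psi)
\]
is entire and satisfies $\Lambda(s,\psi)=W(\psi)\Lambda(1-s,\psi)$.

An integral ideal $\fc$ is \emph{primitive} if it is coprime to $\bar\fc$. Each ideal prime to $\ff$ is uniquely the product of an ideal of $F$ and a primitive ideal. Hence
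\begin{equation}\label{factor}
L(s,\psi)=L^{\ff}(2s,\eta)\sum_{\substack{\fc\text{ primitive}\\ (\fc,\ff)=1}}\frac{\psi(\fc)}{N\fc^{s}},
\end{equation}
where $L^{\ff}$ omits the Euler factors at the primes below $\ff$.

\subsection{Angles}
Write $\Z_P=\prod_{p\in P}\Z_p$ and $\Q_P=\prod_{p\in P}\Q_p$. Fix $0\neq\delta\in\OO_K$ with $\bar\delta=-\delta$, and put $\fo=\prod_{p\in P}p^c(\OO_F\otimes\Z_p)$, where $c\geq3$. For a $P$-number $m$, the usual power series show that
\begin{equation}\label{Um}
U_m:=\{a+b\delta:\ a\in1+\fo,\ b\in m\fo\}=(1+\fo)\times\exp(\delta m\fo).
\end{equation}
We fix $c$ so large that $\varphi$ is trivial on $U_1$. Each $\alpha\in U_1$ is uniquely of the form $u\exp(\delta x(\alpha))$ with $u\in1+\fo$. We call $x(\alpha)\in\fo$ the \emph{angle} of $\alpha$. Note that $\alpha/\bar\alpha=\exp(2\delta x(\alpha))$.

Let $\fg$ be the part of the conductor of $\varphi$ prime to $P$, and let $\cR$ be the group of $\alpha\in K^\times\cap U_1$ congruent to $1$ modulo $\fg$. The ideals prime to $P$ and $\fg$ fall into finitely many classes, say $h$, modulo the ideals generated by elements of $\cR$. We represent the classes by ideals $\fb^{-1}$ with $\fb$ integral. A unit $\epsilon\in\cR$ has angle $0$, since $\epsilon/\bar\epsilon$ is a root of unity. For $\alpha\in\cR$ we have
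\[
\varphi((\alpha))=\varphi_\infty(\alpha),\qquad \chi((\alpha))=\chi_*(x(\alpha)),
\]
where $\chi_*$ is an additive character of $\fo\cong\Z_P^2$. Let $q$ be its order. The order of $\chi$ divides $hq$. We assume until Section 6 that every $p\in P$ divides $q$.

The kernel of $\chi_*$ has the form
\[
\ker\chi_*=\Z_Pe+q\fo,
\]
where $e$ is part of a basis of $\fo$. After changing $e$ modulo $q\fo$, we have $e(\OO_F\otimes\Z_P)=\fe\fo$ for an ideal $\fe$ of $F$ which divides $q$. This ideal has no rational prime factor, so $N\fe$ also divides $q$. Put
\[
\kappa:=1/N\fe,\qquad Q:=\kappa q^2\geq q.
\]
The largest $\OO_F$-submodule of $\ker\chi_*$ is $q(\fe')^{-1}\fo$, as one checks separately for $p$ split, inert and ramified in $F$. So the exponents of $\ff$ differ from those of $q(\fe')^{-1}\OO_K$ by bounded amounts, and
\begin{equation}\label{AQ}
A\asymp Q.
\end{equation}

For $x_0\in\fo$, the \emph{packet} $\cP(\fb,x_0)$ is the set of primitive ideals $\alpha\fb^{-1}$ with
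\[
\alpha\in\fb\cap\cR,\qquad x(\alpha)\in x_0+\Z_Pe+q\fo.
\]
The primitive ideals prime to $P$ and $\fg$ at which $\chi$ takes a given value form a union of at most $h$ packets.

\begin{lemma}\label{repulsion}
Let $\alpha\fb^{-1}$ and $\beta\fb^{-1}$ be distinct primitive ideals of norm at most $X$, with $\alpha,\beta\in\cR$. If $x(\alpha)-x(\beta)\in\fm\fo$ for an ideal $\fm$ of $F$ supported above $P$, then $N\fm\ll X$.
\end{lemma}
\begin{proof}
Since the ideals are primitive and distinct, $\alpha/\beta\notin F$. So $\alpha\bar\beta-\bar\alpha\beta$ is a non-zero element of $\fm\OO_K$. Its norm is at most $16N(\alpha\beta)\ll X^2$.
\end{proof}

\subsection{Galois Conjugates}
The character $\varphi_0(\mathfrak a)=\varphi(\mathfrak a)N\mathfrak a^{1/2}$ is algebraic. For $\sigma\in\mathrm{Aut}(\C)$, we write $\psi^\sigma$ for the unitary normalization of $(\varphi_0\chi)^\sigma$. Blasius's proof of Deligne's conjecture for Hecke characters of CM fields \cite{Bl} shows that the critical values of the conjugates of an algebraic Hecke character are the conjugates of one algebraic number, multiplied by non-zero periods. In particular,
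\begin{equation}\label{blasius}
L(1/2,\psi)=0\iff L(1/2,\psi^\sigma)=0.
\end{equation}

\begin{lemma}\label{conjugates}
There is an integer $B$, independent of $\chi$, with the following properties. The character $\xi:=\chi^B$ is unramified outside $\ff$. For every $i\in\Z$, the character $\psi\xi^i$ is a conjugate of $\psi$ and has the same conductor and root number as $\psi$.
\end{lemma}
\begin{proof}
Let $E$ be a number field containing the normal closure of $K$ and the values of $\varphi_0$ on the finite ideles. If $\sigma$ fixes $E$, then $\psi^\sigma=\varphi\chi^\sigma$, and this has conductor $\ff$.

Up to a factor independent of $\chi$, the root number is the product of the finite local constants of $\varphi_0\chi$ at the central point. Applying $\sigma$ to these Gauss sums conjugates the multiplicative character, and dilates the additive character by the value $a\in\widehat\Z^\times$ of the cyclotomic character at $\sigma$. The dilation multiplies the product by $\psi^\sigma(a)=\eta(a)$ \cite[\S3]{Ta}, which is $1$ if $\sigma$ fixes enough roots of unity. After enlarging $E$, we therefore have $W(\psi^\sigma)=W(\psi)^\sigma=W(\psi)$ for all $\sigma$ fixing $E$.

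Now take $B$ divisible by $h$, by the primes in $P$, by the conductor of $E\cap\Q^{\rm ab}$, and by the order of $\varphi$ on $\widehat\OO_K^\times$. Then $1+Bi$ is prime to the order of $\chi$, and $\chi^{1+Bi}=\chi^\sigma$ for some $\sigma$ fixing $E$. Finally, $\varphi^B$ is unramified, so $\xi=\psi^B\varphi^{-B}$ is unramified outside $\ff$.
\end{proof}

\section{The First Moment}
\subsection{Approximate Functional Equation}
Define $r\in\{0,1\}$ by $W(\psi)=(-1)^r$. We integrate $\Lambda(\frac12+s,\psi)s^{-r-1}$ over $\mathrm{Re}(s)=2$, move the contour to $\mathrm{Re}(s)=-2$, and apply the functional equation. By \eqref{factor} this gives
\begin{equation}\label{afe}
L^{(r)}(1/2,\psi)=2\sum_{\substack{\fc\text{ primitive}\\ (\fc,\ff)=1}}\frac{\psi(\fc)}{\sqrt{N\fc}}\,\Phi_r\Big(\frac{N\fc}{A}\Big),
\end{equation}
where
\[
\Phi_r(u)=\frac1{2\pi i}\int_{(2)}L^{\ff}(1+2s,\eta)\frac{\Gamma_k(\frac12+s)}{\Gamma_k(\frac12)}\,u^{-s}\frac{ds}{s^{r+1}}.
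\]
The function $\Phi_r$ depends on $\chi$ only through the support of $\ff$, for which there are finitely many possibilities. Put $c_\eta=L^{\ff}(1,\eta)$, so that $c_\eta>0$. Then $\Phi_r(u)\ll u^{-2}$ for $u\geq1$, while for $u\leq1$ a shift to $\mathrm{Re}(s)=-1/4$ gives
\begin{equation}\label{weights}
\Phi_0(u)=c_\eta+O(u^{1/4}),\qquad \Phi_1(u)=c_\eta\log(1/u)+O(1).
\end{equation}

\subsection{Averaging the Coefficients}
Let $\langle\cdot\rangle$ denote the average over $i$ modulo the order of $\xi$. Let $\cC$ be the set of primitive ideals $\fc$ prime to $\ff$ with $\xi(\fc)=1$. By Lemma \ref{conjugates} and \eqref{afe},
\begin{equation}\label{moment}
\cM:=\frac12\big\langle L^{(r)}(1/2,\psi\xi^i)\big\rangle=\sum_{\fc\in\cC}\frac{\psi(\fc)}{\sqrt{N\fc}}\,\Phi_r\Big(\frac{N\fc}{A}\Big).
\end{equation}
Since $\cC$ is stable under conjugation, this sum and its parts below are real.

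\begin{proposition}\label{first}
Let $\chi$ run through a sequence in $\mathcal{X}_P$ along which $r$ is constant, and along which the exponent of every $p\in P$ in $q$ tends to infinity. Then $\cM\gg(\log A)^r$ from some point on.
\end{proposition}

Let $y$ be a large parameter, fixed as $\chi$ varies. Choose a continuous function $\Psi_y$ with values in $[0,1]$, equal to $1$ on $[1/y,y]$ and supported in $[1/(2y),2y]$. We write
\begin{equation}\label{split}
\cM=S_{\rm low}+S_{\rm crit}+S_{\rm rest}.
\end{equation}
Here $S_{\rm low}$ is the part of \eqref{moment} with $N\fc\leq y$, the sum $S_{\rm crit}$ is \eqref{moment} with the extra weight $\Psi_y(N\fc/A)$, and $S_{\rm rest}$ is what remains.

\section{Lattices along the Curve}
We identify $K$ with $F^2$ using the basis $1,\delta$, and let $\mathbf G=\mathrm{Res}_{F/\Q}\SL_2$. Multiplication by $a+b\delta$ has matrix $\left(\begin{smallmatrix}a&\delta^2b\\ b&a\end{smallmatrix}\right)$. For $x_0\in\fo$, $t\in\Z_P$ and a $P$-number $n$, put
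\[
g_t=\exp(\delta(x_0+te))\in\SL_2(\OO_F\otimes\Z_P),\qquad a_n=\begin{pmatrix}1/n&0\\0&n\end{pmatrix}\in\mathbf G(\Q_P).
\]
All estimates in this section are uniform in $e$, $x_0$ and $n$. We give $\Z_P$ the maximum metric and its Haar probability measure.

\subsection{A Four-Dimensional Representation}
Let $V$ be the $\Q$-vector space of matrices
\[
w=\begin{pmatrix}w_0&w_1'\\ w_1&w_2\end{pmatrix},\qquad w_0,w_2\in\Q,\quad w_1\in F.
\]
The group $\mathbf G$ acts by $g\cdot w=g\,w\,{}^tg'$ and preserves the quadratic form $\det w$. Let $V(\Z)$ consist of the matrices with integral entries. We write $|\cdot|$ for a Euclidean norm and $\|\cdot\|_p$ for the $p$-adic maximum norm, on $V$ and on its exterior powers.

For $\alpha=a+b\delta$, let $v(\alpha)\in V$ have coordinates $(w_0,w_1,w_2)=(aa',ba',bb')$. The map $v$ is $\mathbf G$-equivariant, and $v(\alpha)$ determines the line $F\alpha$. The element $a_n^{-1}$ acts by
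\begin{equation}\label{an}
(w_0,w_1,w_2)\longmapsto(n^2w_0,\ w_1,\ n^{-2}w_2).
\end{equation}

Let $\tau_1,\tau_2$ be embeddings of $K$ in $\overline\Q$ with distinct restrictions to $F$, and put $\delta_j=\tau_j(\delta)$. Then $V\otimes\overline\Q=E_1\otimes E_2$, where $E_j=K\otimes_{F,\tau_j}\overline\Q$. For signs $\epsilon=(\epsilon_1,\epsilon_2)$ put
\[
w_\epsilon=w_0+\epsilon_1\delta_1\tau_1(w_1)+\epsilon_2\delta_2\tau_2(w_1)+\epsilon_1\epsilon_2\delta_1\delta_2w_2.
\]
These four linear forms are independent, and $\exp(\delta x)$ multiplies $w_\epsilon$ by $\exp(\epsilon_1\tau_1(\delta x)+\epsilon_2\tau_2(\delta x))$. For $w=v(\alpha)$, each $w_\epsilon$ has complex absolute value $\sqrt{N\alpha}$. Hence
\begin{equation}\label{height}
|v(\alpha)|\asymp\sqrt{N\alpha}.
\end{equation}

For rational $w$, the Galois group of $\overline\Q/\Q$ permutes the numbers $w_\epsilon$ as it permutes the four CM types of $K$. This action is transitive, since $K$ is not biquadratic. So for $0\neq w\in V(\Z)$ the $w_\epsilon$ are non-zero algebraic integers, whose product is a rational integer of size $O(|w|^4)$. It follows that, for any embedding of $\overline\Q$ in $\overline\Q_p$,
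\begin{equation}\label{liouville}
|w_\epsilon|_p\gg|w|^{-4}.
\end{equation}
This is the only place where the hypothesis on $K$ is used.

\begin{lemma}\label{expansion}
Suppose that $\kappa n\geq1$. For $1\leq i\leq3$ and $0\neq\omega\in\bigwedge^iV(\Z)$,
\[
|\omega|\prod_{p\in P}\sup_t\|a_n^{-1}g_t^{-1}\omega\|_p\gg(\kappa n)^{1/2\ell}.
\]
\end{lemma}
\begin{proof}
We may assume that $\omega$ is primitive. Fix $p\in P$, and let $s_p$ be the supremum at $p$. Put $\kappa_p=|N\fe|_p$ and $\lambda_j=\tau_j(\delta e)\in\overline\Q_p$. Then $\prod_p\kappa_p=\kappa$, and
\[
\max(|\lambda_1|_p,|\lambda_2|_p)\asymp1,\qquad|\lambda_1\lambda_2|_p\asymp\kappa_p.
\]
If $f(t)=\sum_j c_j\exp(\mu_jt)$ is a finite sum with $|\mu_j|_p\leq p^{-2}$, then
\begin{equation}\label{vandermonde}
\sup_{t\in\Z_p}|f(t)|_p\geq|c_1|_p\prod_{j\neq1}|\mu_1-\mu_j|_p.
\end{equation}
To see this, apply the operators $f(t)\mapsto f(t+1)-e^{\mu_j}f(t)$ for all $j\neq1$.

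Suppose first that $i=2$. We have $\bigwedge^2(E_1\otimes E_2)=\mathrm{Sym}^2E_1\oplus\mathrm{Sym}^2E_2$. Let $a_j,b_j$ be the coordinates on $E_j$, so that $z_j^\pm=a_j\pm\delta_jb_j$ diagonalize $g_t$. The element $a_n^{-1}$ multiplies the coordinate
\[
b_j^2=(z_j^+-z_j^-)^2/4\delta_j^2
\]
of $\mathrm{Sym}^2E_j$ by $n^{-2}$. This coordinate involves all three eigencoordinates, and their frequencies in $t$ are $0$ and $\pm2\lambda_j$. One of the six eigencoordinates of $\omega$ is $\gg1$. By \eqref{vandermonde} we obtain $s_p\gg\kappa_p^2|n|_p^{-2}$. The product over $p$ is $\gg(\kappa n)^2$, which suffices.

Since $\bigwedge^3V\cong V$, it remains to treat $\omega=w\in V(\Z)$. We give two bounds. First, $\tilde w=g_0^{-1}w$ has norm $1$. The $w_1$-coordinate of $\exp(-\delta e)\tilde w$ is a unit multiple of $e\tilde w_0$, plus an integral combination of $\tilde w_1,\tilde w_1',\tilde w_2$. So for $t=0$ or $t=1$, one of the last two coordinates of $g_t^{-1}w$ is $\gg1$. By \eqref{an}, $s_p\gg1$.

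Second, we have $4\delta_1\delta_2w_2=\sum_\epsilon\epsilon_1\epsilon_2w_\epsilon$. So the last coordinate of $g_t^{-1}w$ is an exponential sum with frequencies $\pm\lambda_1\pm\lambda_2$ and coefficients of size $\asymp|w_\epsilon|_p$. One of the frequencies, say $\mu$, is $\gg1$. Its differences from the other three are $\pm2\lambda_1$, $\pm2\lambda_2$ and $2\mu$. By \eqref{an}, \eqref{liouville} and \eqref{vandermonde}, $s_p\gg\kappa_p|n|_p^{-2}|w|^{-4}$. Altogether,
\[
|w|\prod_ps_p\gg\max\big(|w|,\ \kappa n^2|w|^{1-4\ell}\big)\geq(\kappa n^2)^{1/4\ell}\geq(\kappa n)^{1/2\ell}.\qedhere
\]
\end{proof}

\subsection{Non-Divergence}
A function $f$ on $\Z_P$ is \emph{$(C,\nu)$-good} if, in every ball $I$ and for every $\varepsilon>0$, the set where $|f|<\varepsilon\sup_I|f|$ has relative measure at most $C\varepsilon^\nu$. For $M\in\GL_4(\R)\times\GL_4(\Q_P)$ and $\omega\in\bigwedge^i\Q^4$, put
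\[
\mathbf c(M\omega)=|M_\infty\omega|\prod_{p\in P}\|M_p\omega\|_p.
\]
We use the following case of a theorem of Kleinbock and Tomanov.

\begin{theorem}[{\cite[Theorem 9.3]{KT}}]\label{KT}
Let $t\mapsto M_t$ be continuous on $\Z_P$. Suppose that for $1\leq i\leq4$ and every non-zero $\omega\in\bigwedge^i\Z^4$, the function $\mathbf c(M_t\omega)$ is $(C,\nu)$-good and has supremum at least $1/C$. Then the set of $t$ such that $\mathbf c(M_tw)<\varepsilon$ for some non-zero $w\in\Z[1/P]^4$ has measure $O_{C,\nu,P}(\varepsilon^\nu)$.
\end{theorem}

A \emph{box} is a $\Z_P$-lattice $\cB\subset V(\Q_P)$. It has \emph{distortion at most $D$} if $mu\,V(\Z_P)\subset\cB\subset u\,V(\Z_P)$ for some $u\in\Z[1/P]^\times$ and some $P$-number $m\leq D$. We normalize volume by $\vol V(\Z_P)=1$. To a box we attach the lattices
\[
L_t(\cB)=\{w\in V(\Z[1/P]):\ a_n^{-1}g_t^{-1}w\in\cB\}\subset V(\R),
\]
which have covolume $\asymp\vol(\cB)^{-1}$.

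\begin{proposition}\label{nondiv}
Let $\nu=1/(10\ell)$. Suppose that $\cB$ has distortion at most $D$, and that $\kappa n\geq D^{6\ell}$. Then the set of $t\in\Z_P$ for which $L_t(\cB)$ has a non-zero vector of length less than $\varepsilon\vol(\cB)^{-1/4}$ has measure $O(\varepsilon^\nu)$.
\end{proposition}
\begin{proof}
By scaling we may take $u=1$. Write $\cB=M V(\Z_P)$, and let $I=\vol(\cB)^{-1}$, so that $I\leq D^4$. We apply Theorem \ref{KT} to
\[
M_t=(I^{-1/4},\ M^{-1}a_n^{-1}g_t^{-1}).
\]
For $i=4$ the function $\mathbf c(M_t\omega)$ is constant and $\gg1$. For $i\leq3$, we note that $M^{-1}$ does not decrease norms. By Lemma \ref{expansion}, the supremum is then $\gg D^{-3}(\kappa n)^{1/2\ell}\geq1$.

It remains to check that the functions are good. At $p\in P$, each coordinate of $M_t\omega$ has the form $f(t)=\Lambda(\exp(tY)\omega)$. Here $\Lambda$ is a linear form, and $Y$ is an endomorphism of a space of dimension at most $6$ whose eigenvalues have absolute value at most $p^{-2}$. Let $f_*=\max_{j\leq5}|f^{(j)}(0)|_p$. For $j>5$, the Cayley--Hamilton theorem gives $|f^{(j)}(0)|_p\leq p^{10-2j}f_*$. So the Taylor coefficients of $f$ of index $j>10$ have absolute value at most $p^{10-j}f_*$, while some coefficient of index at most $5$ has absolute value at least $f_*$. By Weierstrass preparation, $|f|_p$ agrees on $\Z_p$ with the absolute value of a polynomial of degree at most $10$. Such polynomials are $(C,1/10)$-good for a fixed $C$, by Lagrange interpolation. Maxima preserve this property, and a product of $\ell$ such functions of separate variables is $(C\ell,\nu)$-good.
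\end{proof}

\subsection{Equidistribution}
Let $G=\mathbf G(\R)\times\mathbf G(\Q_P)$, and let $\Gamma$ be a congruence subgroup of $\SL_2(\OO_F[1/P])$. We need the measure classification of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}, in the arithmetic form due to Tomanov.

\begin{theorem}[{\cite[Theorem 2]{To}}]\label{ratner}
Let $\mathcal U\subset G$ be a one-parameter unipotent subgroup, and let $\mu$ be an ergodic $\mathcal U$-invariant probability measure on $\Gamma\backslash G$. Then there are a connected $\Q$-subgroup $\mathbf L\subset\mathbf G$ with no non-trivial torus quotient over $\Q$, a subgroup $L$ of finite index in $\mathbf L(\R)\times\mathbf L(\Q_P)$, and $g\in G$, such that $\mathcal U\subset g^{-1}Lg$ and $\mu$ is the $g^{-1}Lg$-invariant probability measure on $\Gamma Lg$.
\end{theorem}

\begin{proposition}\label{equid}
Consider a sequence of triples $(e,x_0,n)$ such that $\kappa\gg1$ and the exponent of some fixed $p\in P$ in $n$ tends to infinity. Then, for every bounded continuous function $\Theta$ on $\Gamma\backslash G$,
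\[
\int_{\Z_P}\Theta(1,g_ta_n)\,dt\longrightarrow\int_{\Gamma\backslash G}\Theta(g)\,dg,
\]
where $dg$ is the invariant probability measure.
\end{proposition}
\begin{proof}
Let $\mu_n$ be the measure defined by the left side. The map from $\Gamma\backslash G$ to the space of unimodular lattices in $V$ is proper. So by Mahler's criterion and Proposition \ref{nondiv} with $\cB=V(\Z_P)$, the sequence $\mu_n$ is tight. Pass to a subsequence along which $\mu_n$ tends to a probability measure $\mu$, and the $p$-component of $e$ tends to a limit $e_\infty$. Then $e_\infty\neq0$.

For fixed $s\in\Q_p$ we eventually have $n^2s\in\Z_p$. The substitution $t\mapsto t+n^2s$ multiplies $g_ta_n$ on the right by
\[
a_n^{-1}\exp(\delta n^2se)\,a_n\longrightarrow u(s):=\begin{pmatrix}1&0\\ se_\infty&1\end{pmatrix}.
\]
Hence $\mu$ is invariant under $\mathcal U=\{u(s):s\in\Q_p\}$. We apply Theorem \ref{ratner} to its ergodic components. If $\mathbf L=\mathbf G$, the component is $dg$, as $G$ has no proper subgroup of finite index.

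Suppose that $\mathbf L\neq\mathbf G$. We claim that $\mathbf L$ fixes a non-zero $w\in V(\Z)$. If $\mathbf L$ has a non-trivial unipotent radical, then it lies in a Borel subgroup defined over $\Q$. Having no torus quotient, it lies in the unipotent radical of that subgroup, and so it fixes $v(\alpha)$ for some $\alpha\in K^\times$. Otherwise $\mathbf L$ is semisimple and non-trivial. Over $\overline\Q$ it is then one of the factors of $\SL_2\times\SL_2$, or the graph of an automorphism of $\SL_2$. The factors are not defined over $\Q$. A graph has a line of invariants in $E_1\otimes E_2$, and this line is rational. This proves the claim.

Now $u(s)$ adds $se_\infty w_0$ to $w_1$, so every vector fixed by $\mathcal U$ has first coordinate $0$. Thus each ergodic component other than $dg$ is carried by one of the countably many sets $\Gamma Y_w$, where
\[
Y_w=\{g\in G:\ (g_p^{-1}w)_0=0\},\qquad 0\neq w\in V(\Z).
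\]
It suffices to prove that $\mu(\Gamma Y)=0$ for each compact $Y\subset Y_w$.

There is a $P$-number $C$ with the following property. For each $j\geq1$, the set $Y$ has an open neighbourhood $Y_j$ on which $|g_\infty^{-1}w|<C$ and
\[
g_P^{-1}w\in\cB_j:=\{z\in C^{-1}V(\Z_P):\ |z_0|_p\leq p^{-j}\}.
\]
If $\gamma\cdot(1,g_ta_n)\in Y_j$ with $\gamma\in\Gamma$, then $\gamma^{-1}w$ is a non-zero vector of $L_t(\cB_j)$ of length less than $C$. For fixed $j$, Proposition \ref{nondiv} applies to $\cB_j$ once $n$ is large. Therefore
\[
\mu(\Gamma Y)\leq\liminf\mu_n(\Gamma Y_j)\ll\big(C\vol(\cB_j)^{1/4}\big)^\nu,
\]
and the right side tends to $0$ as $j\to\infty$.
\end{proof}

\section{Explicit Computations}
\subsection{Counting Ideals near the Line}
Let $\cN(X)$ be the number of $\fc\in\cC$ with $N\fc\leq X$.

\begin{proposition}\label{count}
For $X\geq1$ we have
\begin{equation}\label{trivial}
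\cN(X)\ll(\log 2X)^{4\ell}+\sqrt{\kappa X}+X/q.
\end{equation}
Moreover, there is a constant $0<\varpi<1/4$ such that for $1\leq X\leq Q$,
\begin{equation}\label{saving}
\cN(X)\ll X^{1/2}\min(X,Q/X)^{-\varpi}.
\end{equation}
\end{proposition}
\begin{proof}
Write $\fc=\fd\fc_1$, with $\fd$ supported above $P$ and $\fc_1$ prime to $P$. For fixed $\fd$ the value $\chi(\fc_1)^B$ is prescribed, so $\fc_1$ lies in one of at most $hB$ packets. Let $\cN^*(X)$ count the ideals of norm at most $X$ in a single packet $\cP(\fb,x_0)$. We will prove \eqref{saving} for $\cN^*$, as well as
\begin{equation}\label{trivial*}
\cN^*(X)\ll1+\sqrt{\kappa X}+X/q.
\end{equation}
The proposition then follows on replacing $X$ by $X/N\fd$ and summing over $\fd$, since $\sum_\fd N\fd^{-1/4}$ converges. We use repeatedly that consecutive divisors of a $P$-number have bounded ratio.

\smallskip
\emph{Proof of \eqref{trivial*}.} If $m$ divides $\kappa q$, then $m\fe$ divides $q$. So $x_0+\Z_Pe+q\fo$ meets at most $m$ classes modulo $m\fe\fo$, and $N(m\fe)=m^2/\kappa$. When $X/Q$ is small enough, we can choose $m\ll1+\sqrt{\kappa X}$ so that each class contains at most one of our angles, by Lemma \ref{repulsion}. When $X\gg Q$, we use instead the modulus $m\kappa q\fe$, where $m$ is a $P$-number. It has norm $m^2Q$, and at most $\kappa qm^2$ classes occur. Taking $m^2$ of the order of a large multiple of $X/Q$ gives $\cN^*(X)\ll X/q$.

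\smallskip
\emph{Proof of \eqref{saving} for $\cN^*$.} Put $Z=\min(X,Q/X)$ and $H=\sqrt X$. Since $X/q\leq\sqrt{\kappa X}$ for $X\leq Q$, the bound \eqref{trivial*} suffices if $Z$ is bounded or if $\kappa\leq Z^{-1/8}$. So assume that $Z$ is large and $\kappa>Z^{-1/8}$. Let
\[
T=Z^{1/400\ell}.
\]
As $HT^3\leq HZ^{1/2}\leq q$, there is a $P$-number $n$ with $n^2\mid q$ and $n^2\asymp HT^3$. Note that $n\gg Z^{1/4}$. Some $p\in P$ has a power dividing $n$ which is at least $n^{1/\ell}$. So we can choose a power $m_0$ of this $p$ with $m_0\mid n$ and $m_0\asymp T^4$. Put $m=n^2/m_0$, so that $m\asymp H/T$ and $n\mid m$.

For each ideal being counted, choose a generator $\alpha$ as in the definition of the packet, and write $x(\alpha)\in x_0+t_\alpha e+q\fo$. Let $R(t)$ be the number of these ideals with $t_\alpha\equiv t\pmod m$. Then
\begin{equation}\label{intR}
\cN^*(X)=m\int_{\Z_P}R(t)\,dt.
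\end{equation}
Choose $m_1$ with $m\mid m_1\mid n^2$, of the order of a large multiple of $H$. By Lemma \ref{repulsion}, the $t_\alpha$ are distinct modulo $m_1$. Hence $R(t)\ll T$ for all $t$.

We now improve on this for most $t$. If $t_\alpha\equiv t\pmod m$, then
\[
g_t^{-1}\alpha=u\exp(\delta z)=a+b\delta,\qquad u\in1+\fo,\quad z\in m\Z_Pe+n^2\fo.
\]
Here $a$ is a unit, and $b/a=\delta^{-1}\tanh(\delta z)\equiv z\pmod{n^2\fo}$ because $n^2\mid m^2$. The coordinates of $v(g_t^{-1}\alpha)$ are $aa'$, $aa'(b/a)$ and $bb'$. By \eqref{an}, the vector $a_n^{-1}g_t^{-1}v(\alpha)$ therefore lies in the box
\[
\cB=\{w:\ w_0\in n^2\Z_P,\ \ w_1\in m\Z_Pe+n^2\fo,\ \ w_2\in(m/n)^2\Z_P\}.
\]
This box has volume $\asymp m^{-3}n^{-2}\asymp H^{-4}$ and distortion $D\ll m_0^2\ll T^8$. Since $\kappa n\gg Z^{1/8}$ and $D^{6\ell}\ll Z^{3/25}$, Proposition \ref{nondiv} applies.

There is a fixed integer $d$, prime to $P$, such that $d\,v(\alpha)\in V(\Z[1/P])$ for all our $\alpha$. The vectors $d\,v(\alpha)$ counted by $R(t)$ are distinct, lie in $L_t(\cB)$, and have length $O(H)$ by \eqref{height}. Outside a set of $t$ of measure $O(\varepsilon^\nu)$, the non-zero vectors of $L_t(\cB)$ have length $\gg\varepsilon H$, and then $R(t)\ll\varepsilon^{-4}$. By \eqref{intR},
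\[
\cN^*(X)\ll\frac HT\big(\varepsilon^{-4}+T\varepsilon^\nu\big).
\]
Taking $\varepsilon=T^{-1/5}$ gives $\cN^*(X)\ll HT^{-\nu/5}$, as required.
\end{proof}

For the rest of this section, $\chi$ runs through a sequence as in Proposition \ref{first}. The notation $o(1)$ refers to this limit with $y$ fixed. Implied constants in $\ll$ and $O$ do not depend on $y$.

\subsection{Computing $S_{\rm rest}$}
\begin{lemma}\label{rest}
If $r=0$, then $S_{\rm rest}\ll y^{-\varpi}$. If $r=1$, then
\[
S_{\rm rest}+S_{\rm crit}\ll y^{-\varpi}\log A+1.
\]
\end{lemma}
\begin{proof}
We sum over dyadic ranges $N\fc\asymp X$, using \eqref{AQ} and Proposition \ref{count}. A range with $X\leq A$ contributes
\[
\ll\big(X^{-\varpi}+(X/A)^\varpi\big)\big(1+\log(A/X)\big)^r.
\]
For $X\geq A$ we have $\cN(X)\ll X^{1/2}(X/A)^{1/2}$, so such a range contributes $\ll(X/A)^{-3/2}$. When $r=0$, only the ranges $y\leq X\leq A/y$ and $X\geq Ay$ occur. When $r=1$, we sum over all $X\geq y$.
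\end{proof}

\subsection{Computing $S_{\rm low}$}
\begin{lemma}\label{low}
There is a constant $C$ such that, for all large fixed $y$, we eventually have
\[
S_{\rm low}\gg(\log y)^{-C}(\log A)^r.
\]
\end{lemma}
\begin{proof}
By \eqref{weights},
\[
\frac{S_{\rm low}}{(\log A)^r}=c_\eta\Sigma+o(1),\qquad\Sigma:=\sum_{\substack{\fc\in\cC\\ N\fc\leq y}}\frac{\psi(\fc)}{\sqrt{N\fc}}.
\]
Let $\mathcal E_i$ be the sum of $\psi\xi^i(\fc)N\fc^{-1/2}$ over all primitive $\fc$ prime to $\ff$ whose prime factors have norm at most $y$. The identity $1+\sum_{j\geq1}(z^j+\bar z^j)=(1-|z|^2)/|1-z|^2$ gives
\[
\mathcal E_i=\prod_{\{\fl,\bar\fl\}}\frac{1-N\fl^{-1}}{|1-\psi\xi^i(\fl)N\fl^{-1/2}|^2}>0,
\]
where the product is over the pairs of primes $\fl\neq\bar\fl$ not dividing $\ff$ with $N\fl\leq y$. By Jensen's inequality,
\[
\log\langle\mathcal E_i\rangle\geq\langle\log\mathcal E_i\rangle=\sum_{\substack{\fl\in\cC\text{ prime}\\ N\fl\leq y}}\frac{\psi(\fl)}{\sqrt{N\fl}}+O(\log\log y).
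\]
The sum on the right is $O(1)$ once $Q\geq y^2$, by \eqref{saving}. Hence $\langle\mathcal E_i\rangle\gg(\log y)^{-C}$.

On the other hand, $\langle\mathcal E_i\rangle-\Sigma$ is a sum over those $\fc\in\cC$ of norm greater than $y$ whose prime factors have norm at most $y$. The terms with $N\fc\leq\sqrt Q$ contribute $O(y^{-\varpi})$, by \eqref{saving}. The others contribute $o(1)$, being bounded by the tail of a fixed convergent series. So $\Sigma\gg(\log y)^{-C}$ eventually, provided $y$ is large.
\end{proof}

\subsection{Computing $S_{\rm crit}$}
\begin{lemma}\label{crit}
If $r=0$, then $S_{\rm crit}=o(1)$.
\end{lemma}
\begin{proof}
It is enough to show that every subsequence has a further subsequence along which $S_{\rm crit}\to0$. If $\kappa\to0$, then by \eqref{trivial}
\[
S_{\rm crit}\ll_y\frac{\cN(2yA)}{\sqrt A}\ll_y\frac{(\log Q)^{4\ell}}{\sqrt Q}+\sqrt\kappa\longrightarrow0.
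\]
So we may assume that $\kappa$ is constant. Then $\ff$ is eventually divisible by every prime above $P$, and $\cC$ is a union of at most $hB$ packets.

Let $n$ be the largest integer with $n^2\mid q$. Passing to a subsequence, we may assume that $q/n^2$, $A/n^4$, the class of $n$ modulo $\fg$, and the function $\Psi=\Psi_y\Phi_0$ are all constant. On a packet $\cP(\fb,x_0)$, the quantity $\psi(\alpha\fb^{-1})/\varphi_\infty(\alpha)$ is a constant of modulus $1$. It therefore suffices to prove, for fixed $\fb$ and arbitrary varying $x_0$, that
\[
\mathcal S:=\sum_{\alpha\fb^{-1}\in\cP(\fb,x_0)}\frac{\varphi_\infty(\alpha)}{\sqrt{N\alpha}}\,\Psi\Big(\frac{N\alpha}{A\,N\fb}\Big)\longrightarrow0.
\]

The units in $\cR$ form an infinite cyclic group. Choose a continuous, compactly supported function $\varrho(\alpha)$ of $\log|\alpha_1/\alpha_2|$ whose translates by these units sum to $1$. Inserting $\varrho$ turns $\mathcal S$ into a sum over the elements $\alpha$. By \eqref{Um}, the condition that $\alpha\in U_1$ and $x(\alpha)\in x_0+\Z_Pe+q\fo$ has indicator function
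\[
q\int_{\Z_P}\mathbf 1_{U_q}(g_t^{-1}\alpha)\,dt.
\]
We substitute $\alpha=n\beta$, and note that $U_q=n\,a_n\Omega$, where
\[
\Omega=\{a+b\delta:\ a\in1+\fo,\ b\in(q/n^2)\fo\}.
\]
The conditions away from $P$ say that $\beta$ lies in the set $\Xi$ of elements of $\fb[1/P]$ which satisfy $n\beta\equiv1\pmod\fg$, and which do not lie in $\fl\fb[1/P]$ for any prime $\fl$ of $F$ outside $P$. The sets $\Omega$ and $\Xi$ are constant along our sequence, and $\Xi$ is stable under some congruence subgroup $\Gamma$. Define
\[
f(\beta)=\frac{\varphi_\infty(\beta)\varrho(\beta)}{\sqrt{N\beta}}\,\Psi\Big(\frac{n^4N\beta}{A\,N\fb}\Big),\qquad
\Theta(g)=\sum_{\beta\in\Xi}f(g_\infty^{-1}\beta)\,\mathbf 1_\Omega(g_P^{-1}\beta).
\]
Here $f$ is a fixed continuous function of compact support in $(K\otimes\R)^\times$. The sum is locally finite, so $\Theta$ is a fixed continuous function on $\Gamma\backslash G$. We have shown that
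\begin{equation}\label{curveintegral}
\mathcal S=\frac q{n^2}\int_{\Z_P}\Theta(1,g_ta_n)\,dt.
\end{equation}

We check that $\Theta$ is bounded. If $\beta$ and $\tilde\beta$ both contribute to $\Theta(g)$, then $\det(\beta,\tilde\beta)$ lies in a fixed fractional ideal of $\OO_F[1/P]$. It is also bounded at the infinite places and at those above $P$, since $g$ has determinant $1$. So it belongs to a fixed finite set. If two contributing vectors are independent over $F$, then every other one is determined by its determinants with these two. If all contributing vectors are proportional, then by the definition of $\Xi$ their ratios are units of $\OO_F[1/P]$. These ratios are bounded at all places, so they too lie in a fixed finite set. In both cases $\Theta(g)$ has a bounded number of terms.

Finally, multiplication by $(e^{i\theta},1)\in K\otimes\R=\C^2$ is an element $\rho_\theta$ of $\mathbf G(\R)$, and
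\[
\Theta(g\rho_\theta)=e^{-ik_1\theta}\,\Theta(g).
\]
Since $k_1$ is odd, it is non-zero, and so $\int_{\Gamma\backslash G}\Theta(g)\,dg=0$. By \eqref{curveintegral} and Proposition \ref{equid}, $\mathcal S\to0$.
\end{proof}

Proposition \ref{first} now follows from \eqref{split} and Lemmas \ref{rest}, \ref{low} and \ref{crit}, upon fixing $y$ so large that $y^{-\varpi}$ is a small multiple of $(\log y)^{-C}$.

\section{Proof of Theorem \ref{main} and Corollary \ref{ranks}}
\subsection{Root Number $+1$}
Suppose that infinitely many $\chi\in\mathcal{X}_P$ violate (i), or that infinitely many violate (ii), and arrange them in a sequence. We first reduce to the setting of Proposition \ref{first}.

Suppose that for some $p\in P$, the order of $\chi$ on $(\OO_K\otimes\Z_p)^\times$ is bounded along a subsequence. Passing to a further subsequence, we may assume that all the characters have the same restriction to this group as the first one, $\chi_1$. We then replace $\varphi$ by $\varphi\chi_1$, replace $\chi$ by $\chi/\chi_1$, and remove $p$ from $P$. This does not change the characters $\varphi\chi$. The process stops before $P$ is empty, because there are only finitely many unramified anticyclotomic characters.

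At that point, the order of $\chi$ on the units at each $p\in P$ tends to infinity. Since $U_1$ has finite index in the local units and $\chi$ is trivial on $1+\fo$, the exponent of each $p$ in $q$ tends to infinity. By Proposition \ref{first} and Lemma \ref{conjugates}, some $\psi=\varphi\chi$ in our sequence has a conjugate with
\begin{equation}\label{oneconj}
L^{(r)}(1/2,\psi^\sigma)\neq0.
\end{equation}
When $r=0$ this contradicts \eqref{blasius}, and so part (i) is proved.

\subsection{Root Number $-1$}
We use two facts about root numbers. Let $\psi$ be self-dual, and let $\chi$ be anticyclotomic of odd order.
\begin{enumerate}
\item[(a)] Twisting by $\chi$ does not change the contribution of a place of $F$ which splits in $K$, since that contribution is $\psi_w(-1)$ for either place $w$ above it. Nor does it change the contribution of a non-split place at which $\chi$ is unramified, since $\chi$ is trivial there.
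\item[(b)] At an inert prime $\fp$ where $\psi$ is unramified and $\chi$ has conductor $\fp^m$, twisting multiplies the local root number by $(-1)^m$ \cite[Proposition 3.1]{GGP}.
\end{enumerate}

We also use the following standard consequence of the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} and the positivity of the N\'eron--Tate height. Let $\pi$ be a cuspidal representation of $\GL_2$ over $F$ of parallel weight two with trivial central character. Let $\chi_1$ be an anticyclotomic character such that $L(s,\pi_K\otimes\chi_1)$ has root number $-1$. Then $L'(1/2,\pi^\sigma_K\otimes\chi_1^\sigma)$ is non-zero either for all $\sigma\in\mathrm{Aut}(\C)$ or for none.

Part (ii) follows from \eqref{oneconj} and the next lemma. Its proof uses an auxiliary twist, as in \cite{BD}.

\begin{lemma}
Let $\psi$ be self-dual of weight two with $W(\psi)=-1$, and suppose that $L'(1/2,\psi)\neq0$. Then $L'(1/2,\psi^\sigma)\neq0$ for every conjugate $\psi^\sigma$ of root number $-1$.
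\end{lemma}
\begin{proof}
Choose a prime $\fp$ of $F$ which is inert in $K$, lies above an odd prime $p$, and does not divide the conductor of $\psi$. For every large $m$ there is an anticyclotomic character of $p$-power order and conductor $\fp^m$. By (a) and (b), its product with $\psi$ has root number $+1$ when $m$ is odd. Applying part (i) to $\psi$ and $\{p\}$, we find such a character with non-zero twisted central value. As it has odd order, we may write it as $\chi_1^2$ with $\chi_1$ anticyclotomic.

Let $\pi$ be the automorphic induction of $\psi\chi_1$ to $F$. It is cuspidal, of parallel weight two, with trivial central character, and
\[
L(s,\pi_K\otimes\chi_1)=L(s,\psi\chi_1^2)\,L(s,\psi).
\]
This function has root number $-1$ and a simple zero at $s=1/2$. Hence the conjugate product $L(s,(\psi\chi_1^2)^\sigma)L(s,\psi^\sigma)$ has non-zero derivative at $s=1/2$. Since $L(1/2,\psi^\sigma)=0$, the lemma follows.
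\end{proof}

\subsection{Proof of Corollary \ref{ranks}}
The characters $\chi$ of $\mathrm{Gal}(K_\infty/K)$ of finite order belong to $\mathcal{X}_{\{p\}}$, have odd order, and are ramified only at primes split in $K/F$. By (a), $W(\varphi_i\chi)=W(\varphi_i)$ for all of them. Now
\[
L(J/M,s)=\prod_i\prod_{\chi}L(s-\tfrac12,\varphi_i\chi),
\]
where $\chi$ runs over the characters of $\mathrm{Gal}(M/K)$. By Theorem \ref{main}, outside a finite set of pairs $(i,\chi)$ which does not depend on $M$, each factor vanishes at $s=1$ to order exactly $(1-W(\varphi_i))/2$. Summing these orders gives the corollary. \qed

\begin{thebibliography}{BHTY}
\bibitem[BDV]{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Diophantine approximation on planar curves and the distribution of rational points}, Ann. of Math. \textbf{166} (2007).
\bibitem[BY]{BY} V. Beresnevich and L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. \textbf{231} (2023).
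\bibitem[Bl]{Bl} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. \textbf{124} (1986).
\bibitem[BD]{BD} A. Burungale and D. Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{70} (2020).
\bibitem[BHTY]{BHTY} A. Burungale, W. He, Y. Tian and X. Ye, \emph{Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications}, arXiv:2508.19706.
\bibitem[Co]{Co} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque \textbf{346} (2012).
\bibitem[Gr]{Gr} R. Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent. Math. \textbf{72} (1983).
\bibitem[Hi]{Hi} H. Hida, \emph{Non-vanishing modulo $p$ of Hecke $L$-values}, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
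\bibitem[Hs1]{Hs1} M.-L. Hsieh, \emph{On the non-vanishing of Hecke $L$-values modulo $p$}, Amer. J. Math. \textbf{134} (2012).
\bibitem[Hs2]{Hs2} M.-L. Hsieh, \emph{On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields}, J. Reine Angew. Math. \textbf{688} (2014).
\bibitem[Hu]{Hu} P.-C. Hung, \emph{On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms}, arXiv:2612.20898.
\bibitem[Ji]{Ji} H. Jia, \emph{On $L$-functions of Hecke characters and anticyclotomic towers}, arXiv:2412.05867.
\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).
\bibitem[KT]{KT} D. Kleinbock and G. Tomanov, \emph{Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv. \textbf{82} (2007).
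\bibitem[MT]{MT} G. Margulis and G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. \textbf{116} (1994).
\bibitem[MY]{MY} R. Masri and T. Yang, \emph{Nonvanishing of Hecke $L$-functions for CM fields and ranks of abelian varieties}, Geom. Funct. Anal. \textbf{21} (2011).
\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. \textbf{77} (1995).
\bibitem[Ro]{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. \textbf{75} (1984).
\bibitem[RW]{RW} Z. Rudnick and E. Waxman, \emph{Angles of Gaussian primes}, Israel J. Math. \textbf{232} (2019).
\bibitem[Sh]{Sh} N. Shah, \emph{Limiting distributions of curves under geodesic flow on hyperbolic manifolds}, Duke Math. J. \textbf{148} (2009).
\bibitem[Shi]{Shi} G. Shimura, \emph{Abelian Varieties with Complex Multiplication and Modular Functions}, Princeton University Press, 1998.
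\bibitem[Ta]{Ta} J. Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math. \textbf{33}, part 2, 1979.
\bibitem[To]{To} G. Tomanov, \emph{Orbits on homogeneous spaces of arithmetic origin and approximations}, Adv. Stud. Pure Math. \textbf{26} (2000).
\bibitem[Va]{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).
\bibitem[Wa]{Wa} E. Waxman, \emph{Lower order terms for the one-level density of a symplectic family of Hecke $L$-functions}, J. Number Theory \textbf{221} (2021).
\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Studies \textbf{184}, Princeton University Press, 2013.
\end{thebibliography}

\end{document}
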